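# Topology-Hiding Computation with Byzantine Parties: Optimal Resilience without Assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines when parties who know only their own neighbors can compute securely against a Byzantine adversary while keeping the network hidden. Earlier topology-hiding protocols assume that corrupted parties follow the protocol, apart from crashing or choosing their own randomness. Here they may send arbitrary messages and have unlimited computing power, and there is no trusted setup. For $t$ corruptions among $n\ge 3t+1$ parties, it is shown that every function can be computed, with guaranteed output delivery, by one protocol that works on all $(2t+1)$-connected graphs. The topology is hidden perfectly, and the statistical error of the computation is arbitrarily small. Both conditions are necessary for broadcast even in a known graph. More generally, for every adversary structure, topology-hiding computation is possible on a class of graphs exactly when Byzantine broadcast is possible on each of its members. The construction uses random parity constraints whose signs make every topology-dependent correlation cancel. The result concerns feasibility: the communication is doubly exponential in a polynomial of $n$, and logarithmic in the inverse error.

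## I. Introduction

The limits of unconditionally secure computation in a known network are classical. Agreement among $n$ parties, $t$ of whom behave arbitrarily, requires $n\ge 3t+1$ [1], and Dolev showed that the network must also be $(2t+1)$-vertex-connected [2]. These two conditions suffice for computing any function securely [3], [4]. Corresponding conditions are known when the corruptible sets form an arbitrary family [5], [6].

In many networks the pattern of links is itself confidential. Hinkelmann and Jakoby [7] studied this issue information-theoretically and found that some leakage is unavoidable in general graphs. Moran, Orlov and Richelson [8] then defined *topology-hiding computation*, in which a coalition learns nothing about the graph beyond its own links. Against semi-honest parties, who follow the protocol, it is achievable on all connected graphs under standard computational assumptions [9].

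Much less is known when parties deviate. A deviation can be used to measure the network, since its effect may depend on where and when it occurs. Indeed, crashes that disconnect the graph make topology hiding impossible [8]. The same paper gives a computational protocol for a restricted crashing adversary that cannot disconnect the graph. Ball, Boyle, Malkin and Moran [10] handled arbitrary crashes with small leakage by using secure hardware. LaVigne et al. [11] removed the hardware and also allowed adversarially chosen randomness. To our knowledge, feasibility against parties that send arbitrary messages has remained open.

We resolve this question in the unconditional setting. *Whenever Byzantine broadcast is possible in the known graph, every function can be computed securely with the graph perfectly hidden* (Theorem 7). The main step is a protocol that transmits one bit. Each party sends random symbols and occasionally enforces one secretly chosen parity constraint. When the constraints of all parties fit together, a symbol held by the receiver acquires a small bias. The constraints are given positive and negative weights, so that the different routes to the receiver combine by inclusion–exclusion. A single honest route then cancels the dependence on all the others.

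Unconditional topology hiding has recently been studied for semi-honest parties. One corruption can be tolerated on cycles [12] and, for broadcast, on all 2-connected graphs [13]. Subgraphs of wheels were treated in [14], which also tolerates several corruptions on friendship graphs. Several corruptions in graphs of diameter two were addressed in [15], assuming key agreement. The closest of these works to ours is [13], where the parties also enumerate possibilities for the unknown network and suppress those contradicted by their local views. We also use the cancellation of edge symbols across a connected honest subgraph, which comes from Chaum's dining cryptographers protocol [16].

Section II gives the model. Section III constructs and analyzes the transmission protocol. Section IV proves the characterization, and Section V lists the remaining questions.

## II. The Unknown Network with Byzantine Parties

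The parties are the vertices $V=\{1,\dots,n\}$, $n\ge3$, of an undirected graph $G$. We write $G-A$ for the graph obtained by deleting the vertices in $A$, and $E_T(G)$ for the set of edges with an endpoint in $T$. A *sign* is an element of $\{+1,-1\}$, so multiplication of signs is addition modulo two. Empty products equal one.

Communication takes place in synchronous rounds over the edges, which are private and authenticated. Each party knows $n$, its own identity and the identities of its neighbors. The parties have independent private coins and no setup. A protocol runs for a fixed number of rounds, and missing or malformed messages are replaced by a default value.

An *adversary structure* $\mathcal A$ is a public, nonempty family of subsets of $V$ that is closed under taking subsets. Before the execution, the adversary corrupts a set $T\in\mathcal A$, and $H=V\setminus T$ denotes the honest parties. The adversary is computationally unbounded and controls all messages sent by $T$. It is also rushing: in each round it may read the messages addressed to $T$ before choosing its own.

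Let $f$ map $n$ inputs from finite sets to $n$ outputs. In the *ideal execution*, a simulator is given $E_T(G)$ and the inputs of $T$. It submits inputs of its choice for $T$, receives the outputs of $T$, and produces a simulated view. The honest parties always receive their outputs.

**Definition 1.** A protocol *$\epsilon$-securely computes $f$ on a class $\mathcal G$* if, for every $T\in\mathcal A$ and every adversary, there is a simulator with the following property. For all $G\in\mathcal G$ and all inputs, the joint law of the adversary's view and the honest outputs is within total variation distance $\epsilon$ of its ideal counterpart.

Since the simulator sees only $E_T(G)$, this already hides the topology up to error $\epsilon$. Our protocol also has an exact property.

**Definition 2.** A protocol is *perfectly hiding on $\mathcal G$* if, for every $T\in\mathcal A$, every adversary and all inputs, the joint law of the adversary's view and the honest outputs depends on $G\in\mathcal G$ only through $E_T(G)$.

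We call $G$ *admissible* if the following two conditions hold.

- **(A1)** No three members of $\mathcal A$ cover $V$.
- **(A2)** $G-(A\cup B)$ is connected for all $A,B\in\mathcal A$.

When $\mathcal A$ consists of the sets of size at most $t$, with $t\ge1$, these say that $n\ge3t+1$ and that $G$ is $(2t+1)$-connected.

## III. Topology-Hiding Transmission with Byzantine Relays

### A. Known Results

The only result on secure computation that we use concerns the complete network.

**Theorem 1 (Hirt and Maurer [5]).** *Suppose that (A1) holds and that every pair of parties shares a private authenticated channel. Then every $f$ has a protocol that is perfectly secure, with guaranteed output delivery, against active corruption of any $T\in\mathcal A$. No broadcast channel is needed.*

The threshold case is due to Ben-Or, Goldwasser and Wigderson [3]; see [17] for a full proof. In a known graph, the pairwise channels can be emulated by sending shares along suitable paths [4], [6]. Those paths depend on the topology, so we need a different emulation.

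### B. The Probe

Throughout this section $G$ is admissible. We begin with a consequence of admissibility.

**Lemma 2.** *If $A,B\in\mathcal A$ and $v\in A\setminus B$, then $v$ has a neighbor outside $A\cup B$.*

*Proof.* By (A2), the graph $G-((A\setminus\{v\})\cup B)$ is connected. Its vertices are $v$ and the members of $V\setminus(A\cup B)$, and the latter set is nonempty by (A1). ∎

A *probe* is specified by a sender $s$, a receiver $r\ne s$, and a public set $D\in\mathcal A$ containing neither of them. The sender has a bit $b\in\{0,1\}$, and the receiver ends with a private sign $y$. The set $D$ is a guess of $T$. A correct guess will give $y$ a positive bias when $b=1$, and no guess will reveal anything about the graph.

Put $W=V\setminus D$. A party in $W$ is *terminal* if it is $r$ or a neighbor of $r$. Each party knows whether it is terminal.

**1) Tasks and layers.** A *task* of depth $k\ge0$ is a sequence
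$$\tau=(w_0,U_1,w_1,\dots,U_k,w_k),$$
where $w_0,\dots,w_k$ are distinct members of $W$, each $U_i\in\mathcal A$, and $w_{i-1},w_i\notin U_i$. Its *holder* is $w_k$. If $k\ge1$, its *last pair* is $\{w_{k-1},w_k\}$, and it is a *child* of the task obtained by deleting the last two entries. Consecutive vertices need not be adjacent in $G$, so the set of tasks is public.

There is one *layer* $g$ for each task of depth $k\ge1$. We identify it with that task and put $U_g=U_k$. All tasks of depth zero share one further layer $\circ$, for which $U_\circ=D$. The *parent* of a layer $g\ne\circ$ is the layer of the task of which $g$ is a child. Thus the set $\Lambda$ of layers is a tree rooted at $\circ$. Let $M=|\Lambda|$.

Party $v$ *sees* $g$ if $v\notin U_g$, and $\Lambda_v$ is the set of layers it sees. The holder of a task sees the layer of that task and all its children.

**2) The schedule.** For each layer $g$ and each edge $e$ of $G-U_g$, one sign $x_{g,e}$ is sent over $e$, as follows.

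| Case | Sent by | Round |
|---|---|---|
| $e$ has exactly one endpoint in $D$ | that endpoint | $2$ |
| $g$ has depth $k\ge1$ and $e$ is its last pair | $w_{k-1}$ | $k+2$ |
| $g=\circ$ and $e=\{a,r\}$ | $a$ | $n+2$ |
| all other cases | the smaller endpoint | $1$ |

The cases are disjoint, and $k+2\le n+1$. The schedule on an edge depends only on the identities of its endpoints. We regard $y$ as a sign that $r$ sends to nobody, after all other signs.

For $g\in\Lambda_v$, let $\chi_{v,g}$ be the product of $x_{g,e}$ over the edges $e$ of $G-U_g$ at $v$. When $v=r$ and $g=\circ$, include the additional factor $y$. For $S\subseteq\Lambda_v$, put
$$\chi_{v,S}=\prod_{g\in S}\chi_{v,g}.$$

**3) The weights.** Call a task *open in $S$* if its layer belongs to $S$. A nonempty set $S\subseteq\Lambda_v$ is *legal for $v$* if it satisfies three conditions.

- **(C1)** If $g\in S$ and $v$ sees the parent of $g$, then the parent is in $S$. If $v\in W$, then $\circ\in S$.
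- **(C2)** If $g\in S$ and $v$ belongs to the last pair of $g$, then that pair is an edge of $G$.
- **(C3)** Each open task held by $v$ has no child in $S$ if $v$ is terminal, and at least one child in $S$ otherwise.

Party $v$ can check these conditions locally. The purpose of (C3) is that a party can enforce a parity only if it speaks last. It speaks last by opening a child, which passes the same obligation to a neighbor.

Let $\theta$ be the largest power of two not exceeding $1/(2M)$, and let $\delta=2^{-M}\theta^{nM}$. Put $\beta_s=b$, and $\beta_v=1$ for $v\ne s$. Define $a_v(\emptyset)=1$, and $a_v(S)=0$ if $S$ is nonempty and not legal. For legal $S$, define
$$
a_v(S)=
\begin{cases}
\theta^{|S|}, & v\in D,\\[2pt]
\delta\beta_v, & v\in W \text{ terminal},\\[2pt]
\displaystyle\delta\beta_v\prod_{\tau}\Big[-\prod_{g\in S:\ g\text{ child of }\tau}\big(-\theta^{-|D\setminus U_g|}\big)\Big], & v\in W\text{ not terminal},
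\end{cases}\tag{1}
$$
where $\tau$ ranges over the tasks held by $v$ that are open in $S$.

**4) The strategy of a party.** The next lemma turns these signed weights into an ordinary randomized strategy.

**Lemma 3.** *Each party $v$ has a strategy that respects the schedule, uses only its local knowledge, and has the following property. For any fixed values of its incoming signs, it produces given values of its $h_v$ outgoing signs with probability*
$$2^{-h_v}\sum_{S\subseteq\Lambda_v}a_v(S)\chi_{v,S}.\tag{2}$$

*Proof.* First, $\sum_{S\ne\emptyset}|a_v(S)|\le1$. For $v\in D$, the sum is at most $(1+\theta)^M-1\le e^{1/2}-1$. For $v\in W$, it has fewer than $2^M$ terms, each at most $\delta\theta^{-nM}=2^{-M}$.

Next, let $S$ be legal. We claim that $\chi_{v,S}$ contains a sign that $v$ sends strictly later than it receives any sign of $\chi_{v,S}$. There are four cases.

- Suppose $v\in D$. Then $v$ receives only in round 1. Take any $g\in S$. By Lemma 2, $v$ has a neighbor outside $D\cup U_g$, and it sends that neighbor a sign of layer $g$ in round 2.
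- Suppose $v=r$. Since $\circ\in S$, we may take $y$.
- Suppose $v\in W$ is a neighbor of $r$. We may take $x_{\circ,\{v,r\}}$, since only $r$ receives in round $n+2$.
- Suppose $v\in W$ is not terminal. The task $(v)$ is open, so there is a deepest open task $\tau$ held by $v$, say of depth $k$. Any sign of $\chi_{v,S}$ that $v$ receives after round 2 belongs to an open task held by $v$. Hence all received signs of $\chi_{v,S}$ arrive by round $k+2$. By (C3), $\tau$ has a child in $S$. By (C2), the last pair of this child is an edge, and $v$ sends the corresponding sign in round $k+3$.

The strategy is now as follows. Party $v$ privately selects each legal $S$ with probability $|a_v(S)|$, and selects nothing with the remaining probability. It draws all its outgoing signs independently and uniformly in advance. If it selected $S$, it resets the sign identified above, just before sending it, so that $\chi_{v,S}=\operatorname{sgn}a_v(S)$.

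Given the selection of $S$, the probability in question is $2^{-h_v}(1+\operatorname{sgn}(a_v(S))\chi_{v,S})$. Given no selection, it is $2^{-h_v}$. Averaging gives (2). ∎

### C. The Main Result

Fix $T\in\mathcal A$. The *boundary signs* of a probe are those sent on edges between $H$ and $T$. Define
$$Z=\mathbb E\ \prod_{v\in H}\ \sum_{S\subseteq\Lambda_v}a_v(S)\chi_{v,S},\tag{3}$$
where $\mathbb E$ is the uniform average over the signs on edges inside $H$. Thus $Z$ is a function of the boundary signs, and also of $y$ if $r\in H$.

This function describes the honest parties against every adversary. To see this, run any number of probes in parallel with independent honest coins, and fix the adversary's coins. By induction on the rounds, a given record of signs occurs exactly when it is consistent with the adversary's strategy and with the coins of each honest party. Multiply the probabilities (2) and sum over the signs inside $H$. The probability of given boundary signs and given values $y$ at honest receivers is then
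$$\mathbf 1\{\text{the signs sent by }T\text{ are the adversary's responses}\}\ \prod_{\text{probes}}2^{-h}Z.\tag{4}$$
Here $h$ counts the signs sent from $H$ to $T$ in a probe, plus one if its receiver is honest. The indicator involves only boundary signs.

To compute $Z$, put
$$\psi_g=\prod_{v\in H\setminus U_g}\chi_{v,g}.$$
Signs inside $H$ occur twice and cancel. So $\psi_g$ is the product of the boundary signs of layer $g$, multiplied by $y$ when $g=\circ$ and $r\in H$.

Call a task of positive depth *available* if its last pair is an edge of $G$ or is contained in $T$. Define $F$ on tasks by downward induction on the depth:
$$
F(\tau)=
\begin{cases}
\displaystyle\prod_g\Big(1+\theta^{|D\setminus(U_g\cup T)|}\,\psi_gF(g)\Big), & \text{holder in }T,\\[8pt]
1, & \text{holder honest and terminal},\\[4pt]
\displaystyle1-\prod_g\Big(1-\theta^{-|(D\cap T)\setminus U_g|}\,\psi_gF(g)\Big), & \text{otherwise}.
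\end{cases}\tag{5}
$$
Both products range over the available children $g$ of $\tau$.

**Lemma 4.** *Let $\beta=b$ if $s\in H$, and $\beta=1$ otherwise. Then*
$$Z=1+\beta\,\delta^{|W\cap H|}\,\psi_\circ\prod_{w\in W}F\big((w)\big).\tag{6}$$

*Proof.* Expand (3) as a sum over families $(S_v)_{v\in H}$. Consider a layer $g$ and an edge $e=\{u,v\}$ of $G-(U_g\cup T)$. The sign $x_{g,e}$ occurs only in $\chi_{u,g}$ and $\chi_{v,g}$. A term therefore averages to zero unless $g$ belongs to both of $S_u,S_v$ or to neither.

By admissibility, $G-(U_g\cup T)$ is nonempty and connected. The surviving families are thus exactly those of the form $S_v=S\cap\Lambda_v$, for a unique $S\subseteq\Lambda$. Hence
$$Z=\sum_{S\subseteq\Lambda}\ \prod_{v\in H}a_v(S\cap\Lambda_v)\prod_{g\in S}\psi_g.\tag{7}$$

The empty set contributes 1. Consider a nonempty $S$ with a nonzero coefficient. If $g\in S$ has parent $p$, then (A1) provides a party outside $U_g\cup U_p\cup T$. This honest party sees both layers, so (C1) gives $p\in S$. Thus $S$ is a subtree of $\Lambda$ containing $\circ$.

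Conversely, such a subtree satisfies (C1) at every honest party. Condition (C2) holds at every honest party exactly when all members of $S\setminus\{\circ\}$ are available. Condition (C3) restricts the set $C$ of children of an open task that belong to $S$. The set $C$ is arbitrary for a corrupted holder, empty for an honest terminal holder, and nonempty for any other holder.

We now collect the weights in (1).

- The honest parties in $W$ and the root layer contribute the common factor $\beta\delta^{|W\cap H|}\psi_\circ$.
- Each $g\in S\setminus\{\circ\}$ contributes $\psi_g$, and one factor $\theta$ for each honest member of $D$ that sees it. This gives $\theta^{|D\setminus(U_g\cup T)|}\psi_g$.
- Each open task with an honest nonterminal holder contributes $-\prod_{g\in C}(-\theta^{-|D\setminus U_g|})$.

The choices below different children can be made independently, so we may sum from the leaves upward. We use
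$$\sum_C\prod_{g\in C}z_g=\prod_g(1+z_g),\qquad -\sum_{C\ne\emptyset}\prod_{g\in C}(-z_g)=1-\prod_g(1-z_g),$$
together with $|D\setminus(U_g\cup T)|-|D\setminus U_g|=-|(D\cap T)\setminus U_g|$. The total weight below an open task $\tau$ is then $F(\tau)$. Since all tasks of depth zero are open, (6) follows. ∎

The recursion (5) involves the whole graph. The next lemma removes this dependence.

**Lemma 5 (Cancellation).** *If the holder of $\tau$ is honest and all earlier vertices $w_i$ of $\tau$ are corrupted, then $F(\tau)=1$ identically.*

*Proof.* We first prove a more general claim. Suppose that $G-(D\cup T)$ contains a simple path from the holder $v$ of a task $\tau$ to a terminal party, and that this path avoids the earlier vertices of $\tau$. Then $F(\tau)=1$.

We use induction on the length of the path. If $v$ is terminal, the claim is part of (5). Otherwise, let $u$ be the next vertex on the path, and consider the child
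$$g=(\tau,T,u).$$
This is a task, because $T\in\mathcal A$, both $v$ and $u$ are honest, and $u\in W$ is not a vertex of $\tau$. It is available, because $\{v,u\}$ is an edge. The induction hypothesis, applied to the rest of the path, gives $F(g)=1$.

Since $U_g=T$, layer $g$ has no boundary signs, so $\psi_g=1$. Also $(D\cap T)\setminus U_g=\emptyset$. The factor belonging to $g$ in the last line of (5) is therefore $1-1=0$. Hence $F(\tau)=1$, whatever the other factors are.

It remains to find such a path under the hypothesis of the lemma. The graph $G-(D\cup T)$ is connected, contains the holder, and contains no earlier vertex of $\tau$. It also contains a terminal party. This is $r$ if $r\notin T$. If $r\in T$, it is a neighbor of $r$ outside $T\cup D$, which exists by Lemma 2. ∎

We now define a *transmission* of $b$ from $s$ to $r$ with error parameter $\eta\in(0,1)$. Put
$$\rho=\delta^n,\qquad K=\big\lceil 8\rho^{-2}\ln(2^n/\eta)\big\rceil,$$
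where $\delta$ is taken to be the smallest of the values used by the probes. For every $D\in\mathcal A$ with $s,r\notin D$, run $K$ independent probes with input $b$, all in parallel. The receiver decides 1 if, for some $D$, the average of the $K$ signs $y$ is at least $\rho/2$. Otherwise it decides 0. All other data are discarded.

**Theorem 6.** *Let any finite collection of transmissions be run in parallel on an admissible graph, with fixed input bits at the honest senders. For every $T\in\mathcal A$ and every adversary, the following hold.*

1. *The joint law of the adversary's view and the decisions of all honest receivers depends on $G$ only through $E_T(G)$.*
2. *Each transmission between honest parties is decoded incorrectly with probability at most $\eta$.*
3. *The joint law of the adversary's view and the honest decisions in transmissions with corrupted senders does not depend on the bits transmitted between honest parties.*

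*Proof.*

**1. Hiding.** Evaluate (6) by starting from the tasks of depth zero. By Lemma 5, the recursion returns 1 as soon as it reaches an honest holder. So only the first line of (5) remains, applied to tasks all of whose vertices $w_i$ lie in $T$.

The available children of such a task are determined by $E_T(G)$. So are the monomials $\psi_g$, the number $h$, and the schedule of the boundary signs. Consequently (4) depends on $G$ only through $E_T(G)$. The view and the honest decisions are functions of the variables in (4) and of the adversary's coins.

**2. Reliability.** Let $s,r\in H$. If $b=0$, then $Z=1$ in every probe of this transmission. By (4), its signs $y$ are independent and uniform, whatever the adversary does. Hoeffding's inequality and a union bound over $D$ bound the error by $2^n e^{-K\rho^2/8}\le\eta$.

If $b=1$, consider the probes with $D=T$. In these probes $W=H$ and $\psi_\circ=y$. Lemmas 4 and 5 give
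$$Z=1+\delta^{|H|}y.$$
This does not involve any boundary sign. By (4), the $K$ signs $y$ are independent with mean $\delta^{|H|}\ge\rho$. Their average falls below $\rho/2$ with probability at most $e^{-K\rho^2/8}\le\eta$.

**3. Secrecy.** If $s,r\in H$, then $y$ occurs in (6) only as a factor of $\psi_\circ$. Averaging $Z$ over $y$ therefore gives 1. Summing (4) over the signs $y$ of all transmissions between honest parties thus removes all dependence on their input bits. ∎

Three features of the proof deserve comment.

1. The two classical conditions have separate roles in Lemma 4. Condition (A2) makes the honest parties agree on each layer. Condition (A1) supplies an honest party who ties each layer to its parent.
2. The protocol never identifies $T$. It includes a child for every set in $\mathcal A$, and the child labeled by $T$ produces the zero factor in Lemma 5.
3. Every nonconstant term of (6) contains the sign $y$ of an honest receiver, which nobody else sees. Secrecy through a modulo-additive mask known only to the receiver appears, for wiretap channels, in the work of Lai, El Gamal and Poor [18].

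### D. The Single-Fault Example

Let $t=1$, let $G$ be 3-connected, and let $T=\{u\}$. There are two kinds of probes.

1. *The guess is $D=\{u\}$.* Then $Z=1+b\,\delta^{n-1}y$. Nothing that $u$ sends can change the bias of $y$.

2. *The guess does not contain $u$.* Then
$$Z=1+\beta\,\delta^{|W|-1}\psi_\circ\prod_{g=(u,U,w)}\big(1+\theta^{|D\setminus U|}\psi_g\big),$$
where $w$ ranges over the neighbors of $u$ outside $D$, and $U$ over the sets of size at most one that avoid $u$ and $w$. If $s$ and $r$ are honest, party $u$ can alter the bias of $y$ when $b=1$, but it cannot create a bias when $b=0$. The effect of any attack is given by a formula that involves only its own links. In particular, the signs it sends in rounds $4,\dots,n+1$ have no effect, whatever its distance from $r$.

## IV. The Classical Conditions Are Sufficient

We now pass from one bit to arbitrary functions. *Broadcast from $s$* is the function that gives every party the input bit of $s$.

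**Theorem 7.** *Let $n\ge3$, let $\mathcal A$ be an adversary structure, and let $\mathcal G$ be a class of graphs on $V$. The following are equivalent.*

1. *Every graph in $\mathcal G$ is admissible.*
2. *For every $f$ and every $\epsilon>0$, some protocol $\epsilon$-securely computes $f$ on $\mathcal G$ and is perfectly hiding on $\mathcal G$.*
3. *For every $G\in\mathcal G$ and $s\in V$, broadcast from $s$ can be $\epsilon$-securely computed on the single known graph $G$, for some $\epsilon<1/3$.*

*In particular, for a threshold $t\ge1$, the exact conditions are $n\ge3t+1$ and $(2t+1)$-connectivity.*

*Proof.* Statement 2 clearly implies statement 3.

**1. Converse (3 implies 1).** This direction is classical [1], [2]. We give the covering argument of Fischer, Lynch and Merritt [19] in the form needed here. Suppose that $G\in\mathcal G$ is not admissible.

- If (A1) fails, partition $V$ into three nonempty sets $X,B,Y\in\mathcal A$. This is possible because $n\ge3$ and $\mathcal A$ is closed under subsets.
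- Otherwise (A2) fails. Partition $V$ into $X,A,B,Y$, where $A,B\in\mathcal A$, the sets $X$ and $Y$ are nonempty, and no edge joins $X$ to $Y$.

Choose $s\in X$. Form a network with two copies $v_0,v_1$ of every party. For $i=0,1$, an edge $\{u,v\}$ between $B$ and $Y$ gives the edge $\{u_i,v_{1-i}\}$, and any other edge gives $\{u_i,v_i\}$. Run the supposed broadcast protocol on this network, with input $i$ at $s_i$.

Suppose that we choose one copy of each party outside some $T\in\mathcal A$, so that every edge of $G-T$ joins the chosen copies. These copies then behave as the honest parties of an execution on $G$, in which the adversary simulates all the other copies.

When (A1) fails, we apply this in three ways. With $T=B$ and copies $X_0,Y_0$, the parties in $Y_0$ output 0. With $T=Y$ and copies $X_1,B_1$, those in $B_1$ output 1. With $T=X$ and copies $B_1,Y_0$, these outputs agree. Each of the three events fails with probability at most $\epsilon$, and they cannot all occur. Thus $\epsilon\ge1/3$.

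In the other case, take $T=B$ with copies $X_0,A_0,Y_0$, and then $T=A$ with copies $X_1,B_1,Y_0$. The parties in $Y_0$ must output 0 in the first interpretation and 1 in the second. Thus $\epsilon\ge1/2$.

**2. Achievability (1 implies 2).** We may assume that $\epsilon<1$.

*a) The protocol.* Let $\Pi$ be the protocol for $f$ given by Theorem 1, padded to have a fixed communication pattern with $R$ rounds and $L\ge1$ bits in total. Emulate its rounds in order. In each round, send all its bits by parallel transmissions with $\eta=\epsilon/L$. An honest party treats its decisions as the bits received in $\Pi$. The resulting protocol is the same for all admissible graphs.

*b) Perfect hiding.* Condition on the adversary's view and on the honest states of $\Pi$ at the start of an emulated round. These states determine the honest input bits of that round. By part 1 of Theorem 6, the conditional law of the next view and states depends on $G$ only through $E_T(G)$. Induction over the rounds gives Definition 2.

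*c) Removal of decoding errors.* Given $E_T(G)$, let $G'$ be the lexicographically first admissible graph with $E_T(G')=E_T(G)$. By step (b), it suffices to simulate the execution on $G'$.

Modify that execution so that every bit sent between honest parties is received correctly. The original and modified executions can be coupled to agree until the first decoding error. By part 2 of Theorem 6, their distance is at most $L\eta=\epsilon$.

In the modified execution, the decisions of transmissions between honest parties are not used. By part 3 of Theorem 6, we may run all those transmissions with input 0 without changing the law of the view and the honest outputs.

*d) Simulation.* We define an adversary against $\Pi$ in the complete network. In each round, it first receives the bits that honest parties address to $T$. It then runs that round's transmissions internally on $G'$, playing the honest parties against the given adversary. For transmissions from $H$ to $T$, it uses the bits just received. For transmissions within $H$, it uses 0. Transmissions with a corrupted sender need no honest input. Finally, on behalf of each corrupted sender, it sends the bits that the simulated honest receivers decided on.

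The view of the given adversary and the honest outputs now have exactly the law of the modified execution in step (c). The new adversary uses $G$ only through $G'$, and hence only through $E_T(G)$. Theorem 1 gives a perfect ideal simulator for it, and this simulator satisfies Definition 1. ∎

The protocol takes $(n+2)R$ rounds, independently of $\epsilon$. Its communication is large. We have $M\le n(n|\mathcal A|)^n=2^{O(n^2)}$, and each transmission uses at most $2^nK$ probes of at most $Mn^2$ signs each. The total is therefore at most
$$2^{2^{O(n^2)}}\,L\log(2L/\epsilon)$$
bits. For a fixed number of parties and a fixed function, error $2^{-\kappa}$ costs $O(\kappa)$ bits.

Theorem 7 is consistent with the impossibility of hiding the topology under crashes [8], [10]. The adversaries in those results disconnect the honest parties, which (A2) excludes.

## V. Conclusion

Against an unbounded Byzantine adversary, and without setup, hiding the network requires no more connectivity and no more honest parties than broadcast does in a known network. Under these conditions, every function can be computed with guaranteed output delivery. The adversary's view, even together with the honest outputs, is exactly independent of the links it does not touch.

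The main remaining question is efficiency. Our bias is extremely small, and we do not know whether communication polynomial in $n$ is possible. We have also assumed static corruptions and a public set of parties, and our computation has a nonzero, though arbitrarily small, error. Whether these restrictions can be removed at the same resilience is left open.

## References

[1] M. Pease, R. Shostak, and L. Lamport, "Reaching agreement in the presence of faults," *J. ACM*, vol. 27, 1980.

[2] D. Dolev, "The Byzantine generals strike again," *J. Algorithms*, vol. 3, 1982.

[3] M. Ben-Or, S. Goldwasser, and A. Wigderson, "Completeness theorems for non-cryptographic fault-tolerant distributed computation," in *Proc. STOC*, 1988.

[4] D. Dolev, C. Dwork, O. Waarts, and M. Yung, "Perfectly secure message transmission," *J. ACM*, vol. 40, 1993.

[5] M. Hirt and U. Maurer, "Player simulation and general adversary structures in perfect multiparty computation," *J. Cryptology*, vol. 13, 2000.

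[6] M. V. N. A. Kumar, P. R. Goundan, K. Srinathan, and C. Pandu Rangan, "On perfectly secure communication over arbitrary networks," in *Proc. PODC*, 2002.

[7] M. Hinkelmann and A. Jakoby, "Communications in unknown networks: Preserving the secret of topology," *Theoretical Computer Science*, vol. 384, 2007.

[8] T. Moran, I. Orlov, and S. Richelson, "Topology-hiding computation," in *Proc. TCC*, 2015.

[9] A. Akavia, R. LaVigne, and T. Moran, "Topology-hiding computation on all graphs," in *Proc. CRYPTO*, 2017.

[10] M. Ball, E. Boyle, T. Malkin, and T. Moran, "Exploring the boundaries of topology-hiding computation," in *Proc. EUROCRYPT*, 2018.

[11] R. LaVigne, C.-D. Liu-Zhang, U. Maurer, T. Moran, M. Mularczyk, and D. Tschudi, "Topology-hiding computation beyond semi-honest adversaries," in *Proc. TCC*, 2018.

[12] M. Ball, E. Boyle, R. Cohen, T. Malkin, and T. Moran, "Is information-theoretic topology-hiding computation possible?" in *Proc. TCC*, 2019.

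[13] M. Ball, E. Boyle, R. Cohen, L. Kohl, T. Malkin, P. Meyer, and T. Moran, "Topology-hiding communication from minimal assumptions," *J. Cryptology*, vol. 36, art. 39, 2023.

[14] D. Banoun, E. Boyle, and R. Cohen, "Information-theoretic topology-hiding broadcast: Wheels, stars, friendship, and beyond," in *Proc. ITC*, 2024.

[15] D. Banoun, E. Boyle, and R. Cohen, "Topology-hiding computation from key agreement in diameter-two graphs," Cryptology ePrint Archive, Paper 2026/996, 2026.

[16] D. Chaum, "The dining cryptographers problem: Unconditional sender and recipient untraceability," *J. Cryptology*, vol. 1, 1988.

[17] G. Asharov and Y. Lindell, "A full proof of the BGW protocol for perfectly secure multiparty computation," *J. Cryptology*, vol. 30, 2017.

[18] L. Lai, H. El Gamal, and H. V. Poor, "The wiretap channel with feedback: Encryption over the channel," *IEEE Trans. on Information Theory*, vol. 54, 2008.

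[19] M. J. Fischer, N. A. Lynch, and M. Merritt, "Easy impossibility proofs for distributed consensus problems," *Distributed Computing*, vol. 1, 1986.
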